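\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Boundary actions of $\GL_n(\Z)$ and $C^0$ global semi-rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

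\begin{abstract}
Let $n\ge 3$. We prove that every faithful action of $\GL_n(\Z)$ by homeomorphisms on the $(n-1)$-sphere is semi-conjugate to the linear action, up to an automorphism of the group. For odd $n$, every nontrivial action of $\SL_n(\Z)$ by homeomorphisms on $\RP^{n-1}$ is semi-conjugate to the projective action or to its dual. We assume no regularity and no closeness to an algebraic action. These results are a global counterpart to the $C^0$ local semi-rigidity theorem of Connell, Islam, Nguyen and Spatzier, and a topological counterpart to the smooth classification of Brown, Rodriguez Hertz and Wang.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Zimmer program predicts that actions of higher rank lattices on compact manifolds have an algebraic origin. For $\SL_n(\Z)$ and $\GL_n(\Z)$, $n\ge3$, the smallest algebraic actions with infinite image are the boundary actions on the sphere $\Sph^{n-1}$ and on the projective space $\RP^{n-1}$. For differentiable actions the prediction is now a theorem up to this critical dimension. Brown, Fisher and Hurtado showed that smooth actions in dimension less than $n-1$ have finite image \cite{BFH}. Brown, Rodriguez Hertz and Wang showed that a $C^r$ action, $r>1$, of a lattice in $\SL_n(\R)$ on a closed connected $(n-1)$-manifold either has finite image or is, on a subgroup of index at most two, conjugate to a boundary action \cite{BRHW24}.

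Much less is known for actions by homeomorphisms, where there are no derivatives to which superrigidity could be applied. Actions of higher rank lattices on the circle are understood through the work of Witte, Ghys and Deroin--Hurtado \cite{Witte,Ghys,DH}. On tori and nilmanifolds, a hyperbolic action on homology can be used to construct semi-conjugacies \cite{BRHW17}, but spheres offer no such linear data. Smith theory has been used to rule out actions: following work of Parwani \cite{Parwani}, Bridson and Vogtmann proved that $\SL_n(\Z)$ acts trivially on every mod $2$ homology sphere of dimension less than $n-1$ \cite{BV}. Weinberger's survey \cite{Weinberger} discusses this circle of problems.

The known $C^0$ rigidity theorems for boundary actions in dimension greater than one are local. Recall that an action $\rho$ on $S$ is \emph{semi-conjugate} to an action $\rho_0$ on $S_0$ if there is a continuous surjection $\phi\colon S\to S_0$ with $\phi\circ\rho(\gamma)=\rho_0(\gamma)\circ\phi$ for all $\gamma$. Connell, Islam, Nguyen and Spatzier proved that every sufficiently small $C^0$ perturbation of the action of a uniform lattice on $G/Q$ is semi-conjugate to that action \cite{CINS}. Their theorem followed results in negative curvature \cite{BM,MM,MMW}, and has since been extended to meandering-hyperbolic actions \cite{Kim} and to lattices in Euclidean buildings \cite{NW}. They ask whether there is a $C^0$ Zimmer program. Such a program would have to describe actions that are far from any algebraic model.

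Our main theorem does this for $\GL_n(\Z)$ on spheres of the critical dimension. Let $\rho_0$ be the linear action of $\GL_n(\Z)$ on the sphere $\Sph^{n-1}$ of rays in $\R^n$. Call an action of $\GL_n(\Z)$ \emph{admissible} if neither $-I$ nor $\diag(-1,-1,1,\dots,1)$ acts trivially. Every faithful action is admissible.

\begin{theorem}\label{thm:main}
Let $n\ge3$, and let $S$ be a closed connected topological $(n-1)$-manifold with the mod $2$ homology of a sphere. Every admissible action $\rho\colon\GL_n(\Z)\to\Homeo(S)$ is semi-conjugate to $\rho_0\circ\theta$ for some automorphism $\theta$ of $\GL_n(\Z)$.
\end{theorem}

The automorphism $\theta$ can be taken in the group generated by $\gamma\mapsto{}^t\gamma^{-1}$ and, when $n$ is even, $\gamma\mapsto\det(\gamma)\gamma$. On projective spaces of even dimension the only hypothesis needed is that the action is nontrivial.

\begin{theorem}\label{thm:proj}
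Let $n\ge3$ be odd. Every nontrivial action of $\SL_n(\Z)$ by homeomorphisms on $\RP^{n-1}$ is semi-conjugate to the projective action or to its dual.
\end{theorem}

To our knowledge these are the first global $C^0$ rigidity theorems for boundary actions in dimension greater than one, and they are new already for $\SL_3(\Z)$ acting on the projective plane. Semi-conjugacy is the best possible conclusion, because orbits can be blown up in the manner of Denjoy \cite[\S4.5]{CINS}. Even the group $\SL_n(\mathbb{Q})$ has continuum many non-conjugate actions on $\Sph^{n-1}$ \cite{GC}. The bound $n\ge3$ is also needed. The group $\GL_2(\Z)$ is an amalgam of two finite groups, and its linear action can be deformed until a unipotent element becomes conjugate to an irrational rotation.

We record two consequences. The first gives the measure-preserving form of Zimmer's conjecture, for homeomorphisms, in the situations above.

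\begin{corollary}\label{cor:measure}
Every action as in Theorem \ref{thm:main} or Theorem \ref{thm:proj} is faithful and preserves no Borel probability measure. In particular it has no finite orbit.
\end{corollary}

The second says that the boundary action survives deformations of any size. This is the analogue of Matsumoto's theorem for surface groups acting on the circle \cite{Matsumoto}; see also \cite{MMW}.

\begin{corollary}\label{cor:deform}
For $n\ge3$, there is an open and closed subset of $\Hom(\GL_n(\Z),\Homeo(\Sph^{n-1}))$ which contains $\rho_0$ and consists of actions semi-conjugate to $\rho_0$.
\end{corollary}

Since $\GL_n(\Z)$ is non-uniform, even the local part of this statement lies outside \cite{CINS}, where the non-uniform case is conjectured.

Our proof relies on the reflections in $\GL_n(\Z)$. It therefore says nothing about torsion-free lattices, or about actions of $\SL_n(\Z)$ on $\Sph^{n-1}$ that do not extend to admissible actions of $\GL_n(\Z)$. We do not know whether the conclusion holds in those cases.

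\subsection*{Outline of the arguments}
By Smith theory, the fixed set of each reflection is a wall that cuts $S$ in two. Each point $p\in S$ thus determines a sign $\eps_p(v,\lambda)$ for every oriented reflection, given by a vector $v$ and a covector $\lambda$. On the reflections of certain finite dihedral subgroups these signs are those of a linear form. This is proved in Section \ref{sec:smith}. There we use Smith theory in the spirit of \cite{Parwani,BV}, together with a rank two case of the theory of topological reflection groups \cite{Straume,Davis}. The rest of the proof, which is the new part, assembles these infinitely many pieces of finite information into a single linear form $\xi$ depending on $p$.

In the model, $\eps(v,\lambda)$ is the sign of $\xi(v)$. So if $\xi(w)>0$, the sign of $(v+kw,\lambda)$ passes from negative to positive as $k$ increases. We call a vector $w$ with this behaviour positive at $p$. Section \ref{sec:strings} shows that positivity is detected by finitely many signs, and that the place where the sign changes is additive in $v$ up to a bounded error. The sign patterns there resemble the biclosed sets of affine root systems \cite{BS}, and the play between unipotent subgroups recalls Witte's argument \cite{Witte}.

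In Section \ref{sec:global} we show that a suitable finite set of positive vectors in one plane forces the existence of $\xi$. The places where the sign changes trace out a curve in a parallel affine plane. A bend in this curve would produce positive vectors that sum to zero, so the curve stays near a straight line, whose slope determines $\xi$ on the plane. The set of points where $\xi$ exists is therefore open. A uniform estimate shows that it is closed, and a computation at a point fixed by $\GL_{n-1}(\Z)$ shows that it is nonempty. Since $S$ is connected, $\xi$ exists everywhere, and it is the semi-conjugacy.

\section{Preliminaries I: Roots and Wall Systems}\label{sec:roots}

Throughout, $n\ge3$, $L=\Z^n$ and $\Gamma=\GL(L)$. A \emph{frame} is an ordered basis of $L$. If $f$ belongs to a given frame, then $f^*\in L^*$ is the corresponding member of the dual basis; it depends on the whole frame. A \emph{plane} is a direct summand of $L$ of rank two. We write $e_1,\dots,e_n$ for the standard frame and $r_i$ for the sign change of $e_i$.

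\subsection{Roots}
A \emph{root} is a pair $\alpha=(v,\lambda)$ of primitive elements $v\in L$ and $\lambda\in L^*$ with $\lambda(v)\in\{1,2\}$. We call $\lambda(v)$ the \emph{type} of $\alpha$ and put $-\alpha=(-v,-\lambda)$. The root $\alpha$ defines the reflection
\[
r_\alpha(y)=y-\frac{2\lambda(y)}{\lambda(v)}\,v ,
\]
and every reflection in $\Gamma$ comes from exactly one pair $\pm\alpha$. A root of type $1$ is $(a,a^*)$, and a root of type $2$ is $(a+b,a^*+b^*)$, for a suitable frame $(a,b,\dots)$. Hence $\Gamma$ is transitive on the roots of each type.

\begin{lemma}\label{lem:stab}
The stabilizer of a root in $\Gamma$ is generated by reflections.
\end{lemma}

\begin{proof}
The stabilizer of $(v,\lambda)$ acts faithfully on $\ker\lambda$, and an element that restricts to a reflection there is a reflection of $L$. In type $1$ the stabilizer is all of $\GL(\ker\lambda)$; choose any basis $g_1,\dots,g_{n-1}$ of $\ker\lambda$. For the root $(a+b,a^*+b^*)$, take $g_1=a-b$ and let $g_2,\dots,g_{n-1}$ be the rest of the frame. Then $L$ is generated by $\ker\lambda$ and $(v+g_1)/2$, so the stabilizer is the subgroup of $\GL(\ker\lambda)$ fixing $g_1$ modulo $2$.

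By the Euclidean algorithm, in both cases the group is generated by the sign changes of the $g_i$ and the transvections $g_j\mapsto g_j+mg_i$. Here $m=2$ if the type is $2$ and $j=1$, and $m=1$ otherwise. The product of such a transvection with the sign change of $g_i$ is a reflection.
\end{proof}

\subsection{Dihedral systems}
A frame $(a,b,\dots)$ defines two sets of roots, which we call \emph{dihedral systems}:
\begin{align*}
B(a,b)&=\pm\{(a,a^*),\ (b,b^*)\}\ \cup\ \pm\{(a+b,a^*+b^*),\ (a-b,a^*-b^*)\},\\
G(a,b)&=\pm\{(a,2a^*-b^*),\ (b,2b^*-a^*),\ (a+b,a^*+b^*)\}\\
&\qquad\cup\ \pm\{(a-b,a^*-b^*),\ (2a+b,a^*),\ (a+2b,b^*)\}.
\end{align*}
In each case the roots in the first set are \emph{inner} and those in the second are \emph{outer}. These are root systems of types $B_2$ and $G_2$. Their reflections generate the symmetry groups of the square $\pm a,\pm b$ and of the hexagon $\pm a,\pm b,\pm(a+b)$, acting trivially on the rest of the frame. Within a given system a root is determined by its vector, and we often name it by that vector. With this convention,
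\begin{equation}\label{eq:overlap}
\begin{gathered}
\text{the roots $a+b$ and $a-b$ of $G(a,b)$ belong to $B(a,b)$,}\\
\text{the roots $a$ and $a+2b$ of $G(a,b)$ belong to $B(a+b,-b)$.}
\end{gathered}
\end{equation}

A function $s$ from a dihedral system to $\{-1,0,1\}$ is \emph{linear} if $s(v,\lambda)=\sgn y(v)$ for some real linear form $y$, possibly zero, on the plane $\langle a,b\rangle$. It is \emph{twisted} if it becomes linear when its sign is changed on the outer roots.

\subsection{Wall systems}

\begin{definition}\label{def:wall}
Let $\Gamma$ act by homeomorphisms on a metrizable space $S$. A \emph{wall system} assigns a sign $\eps_p(\alpha)\in\{-1,0,1\}$ to each point $p$ and root $\alpha$, so that the following hold.
\begin{itemize}
\item[(W1)] We have $\eps_{\gamma p}(\gamma\alpha)=\eps_p(\alpha)$ and $\eps_p(-\alpha)=-\eps_p(\alpha)$, and the set $\{p:\eps_p(\alpha)=1\}$ is open.
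\item[(W2)] We have $\eps_p(\alpha)=0$ if and only if $r_\alpha p=p$.
\item[(W3)] Every $\eps_p$ is linear on every system $B(a,b)$. Moreover, either every $\eps_p$ is linear on every $G(a,b)$, or every $\eps_p$ is twisted on every $G(a,b)$.
\item[(W4)] The element $-I$ has no fixed point, and the element $-r_1$ has a fixed point.
\end{itemize}
We put $\kappa=1$ in the first case of (W3) and $\kappa=-1$ in the second.
\end{definition}

The model is the sphere $\Sph^*$ of rays of linear forms on $\R^n$, with $\eps_\xi(v,\lambda)=\sgn\xi(v)$. The action on $\Sph^*$ is $\rho_0$ composed with the inverse transpose.

Identify $L^*$ with $L$ by the standard frame. If $\eps$ is a wall system for an action $\rho$, then
\[
\eps^\vee_p(v,\lambda)=\eps_p(\lambda,v)
\]
is a wall system for the action $\gamma\mapsto\rho({}^t\gamma^{-1})$, which we call the \emph{dual system}. Indeed, exchanging $v$ and $\lambda$ permutes the dihedral systems of each kind. Within one system, $\lambda$ is a positive multiple of the covector dual to $v$ under an invariant inner product, so (W3) is preserved.

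\section{Preliminaries II: Smith Theory}\label{sec:smith}

In this section $S$ and $\rho$ are as in Theorem \ref{thm:main}. We write $S^H$ for the fixed set of a subgroup or element $H$. Our goal is the following.

\begin{proposition}\label{prop:walls}
After composing $\rho$ with $\gamma\mapsto\det(\gamma)\gamma$ if necessary, which happens only for even $n$, the space $S$ carries a wall system.
\end{proposition}

\subsection{Classical results}
Newman's theorem \cite[III.9]{Bredon} says that the nontrivial homeomorphisms of $S$ of a given prime order stay a definite distance from the identity, and that a nontrivial homeomorphism of finite order has nowhere dense fixed set. We use it in the following form.

\begin{lemma}\label{lem:newman}
Let $g$ be a homeomorphism of $S$ of finite order. Suppose $g$ preserves a nonempty open set $U$ that is not dense, and fixes the frontier of $U$ pointwise. Then $g$ is the identity.
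\end{lemma}

\begin{proof}
The homeomorphism equal to $g$ on $U$ and to the identity elsewhere has finite order and fixes an open set. It is therefore trivial. So $g$ fixes $U$ pointwise, and is trivial too.
\end{proof}

Let $D$ be an elementary abelian $2$-group acting on $S$. By Smith's theorem \cite[III.7]{Bredon}, for each $H\le D$ the set $S^H$ has the mod $2$ \v Cech cohomology of a sphere of some dimension $\nu(H)-1$, where $\nu(H)=0$ means that $S^H$ is empty. Borel's formula \cite[XIII.2]{Borel}, applied to $D/H$ acting on $S^H$, says that
\[
\nu(H)-\nu(D)=\sum_{H\le K,\ [D:K]=2}\bigl(\nu(K)-\nu(D)\bigr).
\]
Equivalently, there is a real representation $E_D$ of dimension $n$ with $\nu(H)=\dim E_D^H$ for all $H\le D$. It is unique up to isomorphism, so it is compatible with restriction to subgroups and with conjugation. If $D$ acts faithfully on $S$ then $E_D$ is faithful, because a proper closed subset of $S$ has no cohomology in degree $n-1$.

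For an involution $g$ put $c(g)=n-\nu(\langle g\rangle)$. By Alexander duality, $S\setminus S^g$ has exactly two components if $c(g)=1$, and is connected if $c(g)\ge2$.

Finally, we need the description of the normal subgroups of $\Gamma$ \cite{Bass,Mennicke}. Every normal subgroup $N$ has a \emph{level} $m\ge0$: it contains the kernel of $\SL_n(\Z)\to\SL_n(\Z/m)$, and all its elements are scalar modulo $m$.

\begin{lemma}\label{lem:torsion}
No nontrivial element of finite order lies in the kernel of $\rho$.
\end{lemma}

\begin{proof}
The kernel does not contain $r_1r_2$, so its level is $0$ or at least $3$. An element of finite order in the kernel acts by conjugation on the lattice of integer matrices, trivially modulo the level. By Minkowski's lemma this action is trivial. So the element is $\pm I$, and $-I$ is not in the kernel.
\end{proof}

\subsection{Reflections act as reflections}

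\begin{lemma}\label{lem:codim}
After composing $\rho$ with $\gamma\mapsto\det(\gamma)\gamma$ if necessary, the following hold. For a diagonal matrix $g\neq I$, the number $c(g)$ is the number of entries $-1$. For every reflection $r$, we have $c(r)=1$.
\end{lemma}

\begin{proof}
Let $D$ be the diagonal subgroup and $\chi_1,\dots,\chi_n$ its coordinate characters. Since $E_D$ is faithful of dimension $n$, its characters form a basis of the character group. This basis is invariant under permutations of coordinates. The only such bases are $\{\chi_i\}$ and, for even $n$, $\{\chi_i\det\}$. In the second case we compose with $\gamma\mapsto\det(\gamma)\gamma$. This proves the first assertion, and the second for reflections of type $1$.

Let $\tau$ be the transposition of $e_1$ and $e_2$. Put $D''=\langle r_1r_2,r_3,\dots,r_n\rangle$ and $D'=\langle D'',\tau\rangle$. Under $D''$, the representation $E_{D'}$ splits into an isotypic plane and $n-2$ isotypic lines. Conjugation by $r_1$ centralizes $D''$ and takes $\tau$ to $r_1r_2\tau$, so $\tau$ has trace zero on the plane. Conjugating by permutations of $e_3,\dots,e_n$ shows that $\tau$ acts by the same sign on all the lines. As $-I$ acts by $-1$, either $c(\tau)=1$ or $c(-\tau)=1$.

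Suppose that $c(-\tau)=1$. Let $k\ge3$ be the odd member of $\{n-1,n\}$. On the lattice of vectors in $\Z^k$ with even coordinate sum, the $k$ sign changes are reflections of type $2$. Identifying that lattice with $\langle e_1,\dots,e_k\rangle$, we obtain distinct commuting conjugates $\tau_1,\dots,\tau_k$ of $\tau$ with product $r_1\cdots r_k$. In the faithful representation attached to the group they generate, the elements $-\tau_i$ are distinct commuting reflections. So their product has $c=k\ge3$. But this product is $-r_1\cdots r_k$, which has at most one entry $-1$. This contradiction shows that $c(\tau)=1$.
\end{proof}

In particular $c(-I)=n$ and $c(-r_1)=n-1$, which gives (W4).

For a reflection $r$ we call $S^r$ its \emph{wall}, and the two components of $S\setminus S^r$ its \emph{sides}. By Lemma \ref{lem:newman}, $r$ exchanges the sides. Any other reflection $r'$ commuting with $r$ preserves each side of $r$. Otherwise $S^{r'}\subset S^r$, whereas $\nu(\langle r'\rangle)=n-1$ and $\nu(\langle r,r'\rangle)=n-2$. By Lemma \ref{lem:stab}, the stabilizer of a root $\alpha$ therefore preserves each side of $r_\alpha$.

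We may thus choose a positive side for one root of each type and transport these choices by $\Gamma$. Let $\eps_p(\alpha)$ be $1$ on the positive side of $\alpha$, $0$ on the wall, and $-1$ on the other side. Then (W1) and (W2) hold.

\subsection{Dihedral groups}

\begin{lemma}\label{lem:dihedral}
Let $R$ be a dihedral system. Either $\eps_p|_R$ is linear for every $p$, or it is twisted for every $p$.
\end{lemma}

\begin{proof}
Let $W$ be the dihedral group of $R$, of order $2m$ with $m\in\{4,6\}$. Let $Z$ be the fixed set of its central involution. That involution takes every root of $R$ to its negative, so $\eps_p|_R=0$ for $p\in Z$. It is conjugate to $r_1r_2$, so $S\setminus Z$ is connected and dense.

\emph{Step 1: a point on two walls of $R$ lies in $Z$.} Such a point $p$ is fixed by a nontrivial rotation in $W$. So it lies in $Z$ or is fixed by a rotation $g$ of order $3$. In the latter case $\eps_p$ is constant on each triple $\{\alpha,g\alpha,g^2\alpha\}\subset R$. It suffices to show that the open set $U$ on which all three signs of such a triple equal $1$ is empty, for then $p$ lies on all the walls of $R$.

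Each of the three reflections of the triple carries the triple to its negative. So it carries $U$ to the open set $U^-$ on which all three signs are $-1$. A frontier point of $U$ lies on one of the three walls. It therefore lies in the closure of $U^-$, hence on all three walls, and so it is fixed by $g$. Since $U$ is $g$-invariant and disjoint from $U^-$, Lemmas \ref{lem:newman} and \ref{lem:torsion} show that $U$ is empty.

\emph{Step 2: the signs off the walls.} Call a point generic if it lies on no wall of $R$. Near a point that lies only on the wall of $\alpha$, the generic points have exactly two sign functions on $R$. These differ only at $\pm\alpha$ and are exchanged by $r_\alpha$. As $S\setminus Z$ is connected, the sign functions of all generic points form one $W$-orbit. Fix one of them, $s$.

Say that $r_\alpha$ is simple for $s$ if $s(r_\alpha\beta)=s(\beta)$ for all $\beta\ne\pm\alpha$ in $R$. Every wall separates $S$, so it meets $S\setminus Z$. Hence $s$ has a simple reflection in each of the two conjugacy classes of reflections of $W$. These two reflections are not perpendicular, since otherwise $s(-\beta)=s(\beta)$ for the remaining roots. We can therefore number the roots so that $\beta_j$ has angle $j\pi/m$ and the two simple reflections are those of $\beta_0$ and $\beta_{m-1}$. Applying first the latter and then the former gives
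\[
s(\beta_j)=s(\beta_{m-2-j})=s(\beta_{j+2})\qquad(0\le j\le m-3).
\]
So $s$ is constant on the inner roots among $\beta_0,\dots,\beta_{m-1}$, and constant on the outer ones. Thus $s$ is linear or twisted, and its whole orbit is of the same kind.

Finally, consider a point that lies only on the wall of $\alpha$. If $y$ is the linear form describing a nearby generic point, then $y+y\circ r_\alpha$ describes the given point.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:walls}]
Only (W3) remains. Since $\Gamma$ is transitive on frames, the alternative in Lemma \ref{lem:dihedral} is the same for all systems $B(a,b)$, and the same for all systems $G(a,b)$. If the signs are twisted on $B(a,b)$, we reverse the choice of positive side for the roots of type $2$.
\end{proof}

\section{Strings of Roots}\label{sec:strings}

Fix a wall system and a point $p$, and write $\eps=\eps_p$. Let $w\in L$ be primitive. A dihedral system \emph{lies over $w$} if it is $B(a,b)$ or $G(a,b)$ for a frame $(a,b,w,\dots)$. A root lies over $w$ if it belongs to such a system. The roots of type $1$ over $w$ are exactly those with $\lambda(w)=0$.

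For a root $\alpha=(v,\lambda)$ over $w$ and $k\in\Z$, put $\alpha+kw=(v+kw,\lambda)$. Let $\tau$ be an integral linear form on $\langle a,b\rangle$. Replacing $a$ and $b$ by $a+\tau(a)w$ and $b+\tau(b)w$ does not change $a^*$ or $b^*$. It thus produces another system over $w$, the \emph{$\tau$-translate}, whose roots are the $\alpha+\tau(v)w$.

\begin{definition}
The \emph{$w$-string} of a root $\alpha$ over $w$ is the sequence $k\mapsto\eps(\alpha+kw)$. It is \emph{definite} if it is constantly $1$ or constantly $-1$. It \emph{rises} if some term is smaller than a later term. It is \emph{increasing} if it equals $k\mapsto\sgn(h+k)$ for some $h\in\frac12\Z$, and then we write $h_w(\alpha)=h$.
\end{definition}

Each of these properties holds for $\alpha$ if and only if it holds for $-\alpha$. For an increasing string, $h_w(-\alpha)=-h_w(\alpha)$ and $h_w(\alpha+kw)=h_w(\alpha)+k$. In the model, $h_w(v,\lambda)$ is $\xi(v)/\xi(w)$ up to rounding.

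\subsection{Passing from one string to another}
A \emph{triangle} is a triple of roots $\alpha_1,\alpha_2,\alpha_3$ in one system over $w$ whose vectors sum to zero and generate the plane $\langle a,b\rangle$. If the system is $G(a,b)$ and $\kappa=-1$, we also require the three roots to be inner. Taking translates, we see that $\alpha_1+iw$, $\alpha_2+jw$, $\alpha_3-(i+j)w$ is again a triangle for all $i,j\in\Z$. By (W3),
\begin{equation}\label{eq:tri}
\text{if $\eps(\alpha_1)\ge0$ and $\eps(\alpha_2)\ge0$, then $\eps(\alpha_3)\le0$, strictly unless $\eps(\alpha_1)=\eps(\alpha_2)=0$.}
\end{equation}
The same holds with all inequalities reversed.

\begin{lemma}\label{lem:transfer}
Let $\alpha_1,\alpha_2,\alpha_3$ be a triangle, and suppose that the $w$-string of $\alpha_1$ rises.
\begin{enumerate}
\item The string of $\alpha_2$ is definite or increasing.
\item If it is not definite, then all three strings are increasing, and
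\[
|h_w(\alpha_1)+h_w(\alpha_2)+h_w(\alpha_3)|\le1 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $i$ with $\eps(\alpha_1+iw)<\eps(\alpha_1+(i+1)w)$. The first of these signs is $\le0$, the second is $\ge0$, and they are not both zero. Suppose that
\[
\eps(\alpha_2+jw)\ge0\ge\eps(\alpha_2+(j+1)w)
\]
for some $j$. The root $\alpha_3-(i+j+1)w$ forms a triangle with $\alpha_1+(i+1)w$ and $\alpha_2+jw$, so its sign is $\le0$. It also forms a triangle with $\alpha_1+iw$ and $\alpha_2+(j+1)w$, so its sign is $\ge0$. One of these two inequalities is strict, which is absurd. Hence in the string of $\alpha_2$ every term $\ge0$ is followed by $1$. This proves (1).

If the string of $\alpha_2$ is increasing then it rises, so the string of $\alpha_1$ is increasing by (1). By \eqref{eq:tri}, the string of $\alpha_3$ takes both values $\pm1$, so it is increasing too. Now choose $i,j$ with $h_w(\alpha_1)+i$ and $h_w(\alpha_2)+j$ in $\{0,\frac12\}$. Then $h_w(\alpha_3)-i-j\le0$ by \eqref{eq:tri}, so the sum is at most $1$. The lower bound is symmetric.
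\end{proof}

\subsection{Positive vectors}

\begin{definition}
A primitive vector $w$ is \emph{positive} at $p$ if the $w$-string of every root of type $1$ over $w$ is increasing.
\end{definition}

The vectors $w$ and $-w$ cannot both be positive. The next result reduces positivity to one frame.

\begin{proposition}\label{prop:criterion}
Let $(w,f_2,\dots,f_n)$ be a frame. Suppose that none of the $w$-strings of the roots $(f_i,f_i^*)$ is definite, and that one of them rises. Then $w$ is positive. Moreover, whenever $w$ is positive, every frame $(a,b,w,\dots)$ satisfies
\begin{equation}\label{eq:additive}
\bigl|h_w(a\pm b,a^*)-h_w(a,a^*)\mp h_w(b,b^*)\bigr|\le3 .
\end{equation}
\end{proposition}

\begin{proof}
The system $B(a,b)$ contains the triangles $a,b,-(a+b)$ and $a,-b,-(a-b)$. By Lemma \ref{lem:transfer}, the strings of all the $(f_i,f_i^*)$ are increasing, and so are all the strings in the systems $B(f_i,f_j)$.

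\emph{Step 1: $\kappa=1$.} Take $a=f_2$ and $b=f_3$. By \eqref{eq:overlap}, the inner root $a+b$ and the outer root $a-b$ of $G(a,b)$ have increasing strings. Let $N$ be large, and put $\tau(a)=-N$ and $\tau(b)=2N$. In the $\tau$-translate of $G(a,b)$ these two roots have signs $1$ and $-1$ respectively.

Suppose $\kappa=-1$. Then the linear form describing the translate is positive on the vectors of both roots, and hence on their sum. So the inner root $\alpha=(a,2a^*-b^*)$ satisfies $\eps(\alpha-Nw)=1$. Using $-\tau$ gives $\eps(\alpha+Nw)=-1$. But $\alpha$ belongs to the inner triangle $a,b,-(a+b)$, so its string is definite or increasing by Lemma \ref{lem:transfer}. This is a contradiction.

\emph{Step 2: if two non-opposite roots of a system over $w$ have increasing strings, then all its roots do.} Let $\alpha_1,\alpha_2$ be the two roots, with vectors $v_1,v_2$. Let $\alpha=(v,\lambda)$ be a root of the system other than $\pm\alpha_1,\pm\alpha_2$. After changing the signs of $\alpha_1$ and $\alpha_2$, we may assume that $v$ is a positive combination of $v_1$ and $v_2$. Choose $\tau$ with $\tau(v_1)$ and $\tau(v_2)$ large and positive. Then $\tau(v)>0$, and (W3), applied to the translates by $\pm\tau$, gives $\eps(\alpha\pm\tau(v)w)=\pm1$. So every string of the system rises. Since $\kappa=1$, every root belongs to a triangle, and Lemma \ref{lem:transfer} applies.

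\emph{Step 3: changing the frame.} Suppose that $(a,a^*)$ and $(b,b^*)$ have increasing strings, for a frame $(a,b,w,\dots)$. By Step 2 and \eqref{eq:overlap}, all strings are increasing in $B(a,b)$, then in $G(a,b)$, and then in $B(a+b,-b)$. Passing from $(a,b)$ to $(a+b,-b)$ does not change the roots $(f,f^*)$ for the members $f\ne a,b,w$ of the frame. Any two frames containing $w$ are related by such moves, permutations, sign changes and additions of multiples of $w$. Hence $w$ is positive.

\emph{Step 4: the estimate.} Let $P,A,B,Q$ be the values of $h_w$ on the roots $a+b$, $a$, $b$, $a+2b$ of $G(a,b)$. Let $X=h_w(a+b,a^*)$ and $Y=h_w(-b,a^*-b^*)$; these are the values on the inner roots of $B(a+b,-b)$. By Lemma \ref{lem:transfer}(2), each of the numbers
\[
A-X-Y,\qquad Q-X+Y,\qquad Q-P-B,\qquad P-A-B
\]
has absolute value at most $1$. Combining them gives $|2X-2P|\le4$. A triangle of $B(a,b)$ gives $|P-h_w(a,a^*)-h_w(b,b^*)|\le1$. This proves \eqref{eq:additive} for the upper signs. For the lower signs, replace $b$ by $-b$.
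\end{proof}

\begin{corollary}\label{cor:open}
Let $(w,f_2,\dots,f_n)$ be a frame. Then $w$ is positive at $p$ if and only if there is $k>0$ with $\eps_p(f_i\pm kw,f_i^*)=\pm1$ for all $i$. In particular, the set of points at which $w$ is positive is open.
\end{corollary}

For a plane $\Pi$, let $\Pi^+$ be the set of nonempty finite sums of positive vectors lying in $\Pi$.

\begin{lemma}\label{lem:monotone}
Let $u\in\Pi^+$, and let $(v,\lambda)$ be a root of type $1$ with $\lambda|_\Pi=0$.
\begin{enumerate}
\item The sign $\eps(v+ku,\lambda)$ is nondecreasing in $k$, and equals $\sgn k$ when $|k|$ is large. In particular $0\notin\Pi^+$.
\item If $w\in\Pi$ is positive, then $h_w(v+u,\lambda)\ge h_w(v,\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\eps(\cdot,\lambda)$ on $\{\lambda=1\}$ does not decrease under translation by a positive vector of $\Pi$, and hence does not decrease under translation by $u$. This gives (2) and the monotonicity in (1). If $u_1$ is one of the positive summands of $u$, then $\eps(v+ku,\lambda)\ge\eps(v+ku_1,\lambda)$ for $k\ge0$, and the reverse inequality holds for $k\le0$. This gives the rest of (1). Roots $(v,\lambda)$ as in the statement exist because $n\ge3$.
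\end{proof}

\begin{lemma}\label{lem:twoplanes}
Let $(u,f_2,\dots,f_n)$ be a frame. If each of the sets $\langle u,f_2\rangle^+$ and $\langle u,f_3\rangle^+$ contains a multiple $ku$ with $k>0$, then $u$ is positive.
\end{lemma}

\begin{proof}
Each $f_i^*$ vanishes on at least one of the two planes. So the $u$-string of $(f_i,f_i^*)$ rises by Lemma \ref{lem:monotone}(1), and Proposition \ref{prop:criterion} applies.
\end{proof}

\section{$C^0$ Global Semi-rigidity}\label{sec:global}

We keep the wall system and the point $p$ of Section \ref{sec:strings}.

\begin{definition}
A plane $\Pi$ is \emph{pinched} at $p$ if it has a basis $w,w'$ of positive vectors such that $Kw-w'$ and $Kw'-w$ lie in $\Pi^+$ for some integer $K\ge1$. A nonzero real linear form $\xi$ on $L$ \emph{directs} $p$ if every primitive vector $u$ with $\xi(u)>0$ is positive at $p$.
\end{definition}

If $\xi$ and $\xi'$ are not positive multiples of each other, some primitive $u$ has $\xi(u)>0>\xi'(u)$. So a form that directs $p$ is unique up to a positive factor. If $\xi$ directs $p$, then every plane on which $\xi$ is nonzero is pinched. Our first goal is the converse: one pinched plane forces $p$ to be directed.

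\subsection{Pinched planes}
We say that $z\in L$ \emph{extends} a plane $\Pi$ if $z$ is primitive in $L/\Pi$.

\begin{proposition}\label{prop:plane}
Let $\Pi$ be pinched. There is a nonzero real linear form $\xi_\Pi$ on $\Pi$ with the following property. If $u\in\Pi$ is primitive and $\xi_\Pi(u)>0$, then $u$ is positive, and for every $z$ extending $\Pi$ the vector $z+ku$ is positive for all large $k$.
\end{proposition}

\begin{proof}
Let $w,w',K$ be as in the definition. Fix $z_0$ extending $\Pi$, and $\delta\in L^*$ with $\delta|_\Pi=0$ and $\delta(z_0)=1$. For $z\in z_0+\Pi$ put
\[
H(z)=h_w(z,\delta),\qquad H'(z)=h_{w'}(z,\delta).
\]
Then $H(z+w)=H(z)+1$ and $H'(z+w')=H'(z)+1$. By Lemma \ref{lem:monotone}(2),
\begin{equation}\label{eq:slopes}
0\le H(z+w')-H(z)\le K,\qquad 0\le H'(z+w)-H'(z)\le K .
\end{equation}
Put $T=K(K+6)$.

\emph{Step 1: if $H(z)>T$ then $z$ is positive, and if $H(z)<-T$ then $-z$ is positive.} The second claim is the first one for $-z_0$ and $-\delta$. So let $H(z)>T$. By \eqref{eq:slopes} we have $H(z-(K+6)w')>0$. This says that $\eps(z-(K+6)w',\delta)=1$, that is, $H'(z)>K+6$. Also $H(z)>K+6$.

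Choose a frame $(w,w',z,f_4,\dots,f_n)$ with $z^*=\delta$. Adding multiples of $w$ to the $f_j$ does not change $z^*$ or the $f_j^*$, so we may assume that $|h_w(f_j,f_j^*)|\le1$ for all $j$. By \eqref{eq:additive} with $a=z$, and by \eqref{eq:slopes},
\[
|h_w(w',w'^*)|\le K+3,\qquad |h_{w'}(w,w^*)|\le K+3 .
\]
Now let $a$ be one of $w',f_4,\dots,f_n$, and apply \eqref{eq:additive} with $b=z$. We get
\[
|h_w(a\pm z,a^*)\mp H(z)|\le K+6,
\]
and therefore $\eps(a\pm z,a^*)=\pm1$. The same conclusion holds for $a=w$, by using $h_{w'}$ and $H'$ instead. By Corollary \ref{cor:open}, $z$ is positive.

\emph{Step 2: $H$ is within bounded distance of an affine function.} Put $g(j)=H(z_0+jw')$, so that $H(z_0+iw+jw')=i+g(j)$. Given $j,k\in\Z$, choose even integers $i_\pm$ with
\[
T<i_\pm+g(j\pm k)\le T+2 .
\]
By Step 1, the vectors $z_\pm=z_0+i_\pm w+(j\pm k)w'$ are positive. Their midpoint $z$ lies in $z_0+\Pi$. If $-z$ were positive, then $z_++z_--z-z=0$ would be a sum of positive vectors in a single plane, contrary to Lemma \ref{lem:monotone}(1). So $H(z)\ge-T$ by Step 1. This gives
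\[
J(j,k):=g(j+k)+g(j-k)-2g(j)\le4T+4 .
\]
The same argument, with $i_\pm+g(j\pm k)$ chosen in $[-T-2,-T)$, gives $J(j,k)\ge-4T-4$. Since
\[
2\bigl(g(j+k)-g(j)-g(k)+g(0)\bigr)=J(j,k)+J(k,j)-J(0,j-k),
\]
the function $g$ is additive up to a bounded error. By Hyers' lemma \cite{Hyers}, $g(j)-sj$ is bounded for some $s\in\R$. Define $\xi(iw+jw')=i+sj$. Then $H(z_0+y)-\xi(y)$ is bounded for $y\in\Pi$.

\emph{Step 3: conclusion.} Let $u\in\Pi$ be primitive with $\xi(u)>0$, and let $z\in z_0+\Pi$. By Steps 1 and 2, both $z+ku$ and $-z+ku$ are positive for all large $k$. Hence $2ku\in\langle u,z\rangle^+$ for such $k$. Complete $u$ to a basis $u,u'$ of $\Pi$, and apply this to $z=z_0$ and to $z=z_0+u'$. The vectors $u,z_0,z_0+u'$ belong to a frame, so $u$ is positive by Lemma \ref{lem:twoplanes}.

It follows that $\xi$, which is normalized by $\xi(w)=1$, is determined by the set of positive vectors in $\Pi$. So it does not depend on $z_0$ or $\delta$, and we may take $\xi_\Pi=\xi$.
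\end{proof}

The form $\xi_\Pi$ is unique up to a positive factor, and it is nonnegative on the positive vectors of $\Pi$.

\subsection{Construction of the linear form}

\begin{proposition}\label{prop:directed}
If some plane is pinched at $p$, then $p$ is directed by a linear form.
\end{proposition}

\begin{proof}
For a plane $\Pi$ and a primitive vector $w\in\Pi$, call the pair $(w,\Pi)$ \emph{good} if $\Pi$ is pinched and $\xi_\Pi(w)>0$.

Suppose that $(w,\Pi)$ is good and that $z$ extends $\Pi$. We claim that $(w,\Pi')$ is good, where $\Pi'=\langle w,z\rangle$. By Proposition \ref{prop:plane}, $w$ is positive, and there is $k_0>0$ such that $\pm z+kw$ are positive for all $k\ge k_0$. Put $w'=z+(k_0+1)w$. For large $K$, the vector $Kw-w'$ is positive, and
\[
Kw'-w=(K-1)w'+(z+k_0w)\in\Pi'^+ .
\]
So $\Pi'$ is pinched. The nonzero form $\xi_{\Pi'}$ is nonnegative on $\pm z+k_0w$, which forces $\xi_{\Pi'}(w)>0$. This proves the claim.

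The planes containing $w$ correspond to the primitive vectors of $L/\Z w$, up to sign. This lattice has rank at least two. So any two of its primitive vectors are joined by a chain in which consecutive members belong to a common basis. By the claim, if $(w,\Pi)$ is good for one plane $\Pi\ni w$, then it is good for all of them.

Let $\mathcal{C}$ be the set of vectors $kw$, where $k\ge1$ and $w$ occurs in a good pair. This set is nonempty by hypothesis. By the previous paragraph, every plane $\Pi$ that meets $\mathcal{C}$ is pinched and satisfies
\[
\mathcal{C}\cap\Pi=\{y\in\Pi:\xi_\Pi(y)>0\}.
\]
Any two vectors lie in a common plane, so $\mathcal{C}$ is closed under addition. Since $\mathcal{C}$ consists of nonzero integer vectors, its convex hull does not contain $0$. Hence there is a nonzero real linear form $\xi$ with $\xi\ge0$ on $\mathcal{C}$.

Let $u$ be primitive with $\xi(u)>0$, and choose a plane $\Pi\ni u$ that meets $\mathcal{C}$. On $\Pi$, the form $\xi$ is nonzero, and is nonnegative wherever $\xi_\Pi$ is positive. So $\xi|_\Pi$ is a positive multiple of $\xi_\Pi$. Thus $\xi_\Pi(u)>0$, and $u$ is positive by Proposition \ref{prop:plane}.
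\end{proof}

\subsection{Continuity}
We now let the point vary. The following estimate is uniform in $p$.

\begin{lemma}\label{lem:uniform}
Suppose that $\xi$ directs $p$. Let $w$ be primitive, and let $(v,\lambda)$ be a root of type $1$ with $\lambda(w)=0$. If $\xi(v)>4\xi(w)>0$, then $\eps_p(v,\lambda)=1$.
\end{lemma}

\begin{proof}
Choose a frame $(w,v,z,\dots)$ with $v^*=\lambda$. The vectors $w$ and $v-4w$ are positive, and $z^*$ vanishes on the plane they span. By Lemma \ref{lem:monotone}(2),
\[
h_w(z+v,z^*)\ge h_w(z+4w,z^*)=h_w(z,z^*)+4 .
\]
By \eqref{eq:additive}, $h_w(v,\lambda)\ge1$.
\end{proof}

\begin{lemma}\label{lem:closed}
If $\xi_j$ directs $p_j$, and if $p_j\to p$ and $\xi_j\to\xi\ne0$, then $\xi$ directs $p$.
\end{lemma}

\begin{proof}
Let $w$ be primitive with $\xi(w)>0$. By Lemma \ref{lem:uniform} and (W1), every root of type $1$ over $w$ with $\xi(v)>4\xi(w)$ has $\eps_p(v,\lambda)\ge0$. Applying this to a root and to its negative, we see that every $w$-string of type $1$ at $p$ is $\ge0$ for large $k$ and $\le0$ for large $-k$. Such a string is not definite, and it rises unless it vanishes identically. By Proposition \ref{prop:criterion}, either $w$ is positive at $p$, or $\eps_p$ vanishes on all roots of type $1$ over $w$. In the second case call $w$ \emph{null}.

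Suppose that $w$ is null. Choose a frame $(w,w',f_3,\dots,f_n)$ with $\xi(w')>0$. Then $w'$ is also positive or null. The $w'$-string of $(f_3,f_3^*)$ consists of signs of roots over $w$, so it vanishes, and $w'$ is null. Every root $(f,f^*)$ of the frame lies over $w$ or over $w'$, so its reflection fixes $p$. The product of these reflections is $-I$, contrary to (W4).
\end{proof}

\begin{theorem}\label{thm:factor}
Let $S$ be a connected metrizable $\Gamma$-space with a wall system, and suppose that some plane is pinched at some point. Then every point $p$ is directed by a unique ray $\phi(p)\in\Sph^*$, and the map $\phi\colon S\to\Sph^*$ is continuous and equivariant.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:directed}, the directed points are exactly the points with a pinched plane. They form a nonempty set, which is open by Corollary \ref{cor:open}. It is closed by Lemma \ref{lem:closed} and the compactness of $\Sph^*$. So it is all of $S$. The graph of $\phi$ is closed by Lemma \ref{lem:closed}, so $\phi$ is continuous. Equivariance follows from (W1).
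\end{proof}

\subsection{Existence of a pinched plane}

\begin{proposition}\label{prop:pole}
For any wall system, either the system or its dual has a pinched plane at some point.
\end{proposition}

\begin{proof}
Let $L'=\langle e_2,\dots,e_n\rangle$, and regard $L'^*$ as the set of covectors vanishing on $e_1$. By (W4) there is a point $p$ fixed by $-r_1$. This element takes every root in $L'\times L'^*$ to its negative, so $\eps=\eps_p$ vanishes on those roots. By (W2) and Lemma \ref{lem:stab}, the point $p$ is fixed by $\GL(L')$. Since $-I$ does not fix $p$, neither does $r_1$. Replacing $p$ by $r_1p$ if necessary, we may assume that $\eps(e_1,e_1^*)=1$. Linearity on the systems $B(e_1,v')$ then gives
\begin{equation}\label{eq:pole}
\eps(\pm e_1+v',\pm e_1^*+\lambda')=\pm1\qquad\text{for all $v'\in L'$, $\lambda'\in L'^*$ with $\lambda'(v')=1$.}
\end{equation}

Consider the root of type $2$
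\[
\alpha=(e_1+3e_2+e_3,\ -e_1^*+e_2^*).
\]
Exchanging its two entries and changing the sign gives $(e_1-e_2,\,-e_1^*-3e_2^*-e_3^*)$. This is the image of $\alpha$ under the element of $\GL(L')$ that sends $e_2$ to $-e_3$, sends $e_3$ to $-e_2+3e_3$, and fixes the other $e_j$. Hence $\eps^\vee(\alpha)=-\eps(\alpha)$. The first paragraph applies equally to the dual system at the same point $p$. Passing to the dual system if necessary, we may therefore assume that $\eps(\alpha)\ge0$.

Put $u=e_1+e_2$, and take the frame $(a,b,u,e_4,\dots,e_n)$ with $a=e_2$ and $b=e_2+e_3$. Then $a^*=e_2^*-e_1^*-e_3^*$ and $b^*=e_3^*$, so $\alpha=(a+b,a^*+b^*)+u$. By \eqref{eq:pole}, the root
\[
\alpha-2u=(-e_1+e_2+e_3,\ -e_1^*+e_2^*)
\]
has sign $-1$. So the $u$-string of the root $a+b$ of $B(a,b)$ rises. The roots $(b,b^*)$ and $(e_j,e_j^*)$, $j\ge4$, lie in $L'\times L'^*$. They have sign zero, so their strings are not definite. By Lemma \ref{lem:transfer}, the string of $(a,a^*)$ is increasing. By Proposition \ref{prop:criterion}, $u$ is positive.

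Since $\GL(L')$ fixes $p$, the vector $e_1+e_2+ke_3$ is positive for every $k\in\Z$. Take $w=e_1+e_2$ and $w'=w+e_3$. Then $w$, $w'$, $2w-w'$ and $2w'-w$ are all positive, so $\langle w,w'\rangle$ is pinched.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:walls} and \ref{prop:pole}, after composing $\rho$ with an automorphism of $\Gamma$, the manifold $S$ carries a wall system with a pinched plane at some point. Theorem \ref{thm:factor} gives a continuous equivariant map $\phi\colon S\to\Sph^*$. Its image is closed and invariant. The action on $\Sph^*$ is minimal: powers of a suitable elementary matrix push any ray towards a coordinate ray, and the orbit of a coordinate ray consists of all rational rays. Hence $\phi$ is surjective.
\end{proof}

\section{Applications of the Main Theorem}\label{sec:applications}

\subsection{Actions on projective space}

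\begin{proof}[Proof of Theorem \ref{thm:proj}]
Since $n$ is odd, the antipodal map of $\Sph^{n-1}$ reverses orientation. So each homeomorphism of $\RP^{n-1}$ has exactly one orientation-preserving lift, and this lift commutes with the antipodal map. We obtain an action of $\Gamma=\SL_n(\Z)\times\{\pm I\}$ on $\Sph^{n-1}$ in which $-I$ is the antipodal map.

Suppose that $r_1r_2$ acts trivially. Then the kernel has level $1$ or $2$. So $\SL_n(\Z)$ acts through the simple group $\SL_n(\Z/2)$, which acts faithfully because the action is nontrivial. For $n\ge5$ this group contains an elementary abelian $2$-group $D$ of rank $2(n-2)>n$, contrary to the faithfulness of $E_D$. For $n=3$ it is the simple group of order $168$. This group does not act faithfully on $\Sph^2$, since finite groups of homeomorphisms of $\Sph^2$ are conjugate into $\mathrm{O}(3)$ \cite{Kolev}.

The action is therefore admissible. Theorem \ref{thm:main} gives a semi-conjugacy to $\rho_0$ or to its dual. It commutes with the antipodal map, so it descends to $\RP^{n-1}$.
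\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:measure}]
The algebraic actions in the two theorems are faithful, and so is any action semi-conjugate to one of them. An invariant probability measure would push forward to one for the algebraic action. By Poincar\'e recurrence, the latter would be carried by the fixed set of each elementary matrix. These fixed sets have empty intersection.
\end{proof}

\subsection{Deformations}

\begin{proof}[Proof of Corollary \ref{cor:deform}]
By Newman's theorem, the admissible actions on $\Sph^{n-1}$ form an open and closed set. For an admissible action, the proof of Lemma \ref{lem:codim} shows that exactly one of $r_1$ and $-r_1$ has a separating fixed set. The other one, say $g$, is recognized by the existence of a path from some point $q$ to $gq$ that misses the fixed set of $g$. This is an open condition on the action. So the set $\mathcal{A}$ of admissible actions in which $r_1$ has a separating fixed set is open and closed.

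For $\rho\in\mathcal{A}$, Section \ref{sec:smith} gives a wall system $\eps$ for $\rho$ itself, unique up to an overall sign. Let $\mathcal{A}_+$ consist of those $\rho$ for which $\eps$ has a pinched plane at some point, and define $\mathcal{A}_-$ in the same way using $\eps^\vee$. By Proposition \ref{prop:pole}, these two sets cover $\mathcal{A}$. The action $\rho_0$ has $\eps_\mu(v,\lambda)=\sgn\lambda(\mu)$, so it lies in $\mathcal{A}_-$. By Theorem \ref{thm:factor} and minimality, every action in $\mathcal{A}_-$ is semi-conjugate to $\rho_0$. It remains to show that $\mathcal{A}_+$ and $\mathcal{A}_-$ are open and disjoint.

Let $\rho_j\to\rho$ in $\mathcal{A}$. Fix one root $\alpha_0$ of each type and a point $q_0$ on its positive side for $\rho$. For large $j$, define signs $\eps^j$ for $\rho_j$ by declaring $q_0$ to be on the positive side of $\alpha_0$. Suppose that $\eps_p(\gamma\alpha_0)=1$. Then a path missing the wall of $\alpha_0$ joins $\rho(\gamma)^{-1}p$ to $q_0$, and the same is true for $\rho_j$ when $j$ is large. So $\eps^j_p(\alpha)=\eps_p(\alpha)$ for large $j$ whenever $\eps_p(\alpha)\ne0$. At a point off the walls of $B(e_1,e_2)$, this shows that $\eps^j$ is linear rather than twisted on that system, so $\eps^j$ is a wall system. By Corollary \ref{cor:open}, a plane pinched for $\eps$ or for $\eps^\vee$ remains pinched for large $j$. Thus $\mathcal{A}_+$ and $\mathcal{A}_-$ are open.

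Finally, suppose that $\rho$ lies in both sets. By Theorem \ref{thm:factor}, any point $p$ is directed by a form $\xi$ for $\eps$, and by a vector $\mu\in\R^n$ for $\eps^\vee$. Choose a frame $(w,v,z,\dots)$ with $\xi(w)>0$ and $z^*(\mu)>0$. Consider the root $\alpha=(v+kw,\ v^*-kz^*)$ of type $1$, with $k$ large. Lemma \ref{lem:uniform} gives $\eps_p(\alpha)=1$. The same lemma for the dual system gives $\eps_p(-\alpha)=1$, a contradiction.
\end{proof}

\end{document}
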